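\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Extension of $\omega$-plurisubharmonic functions]{Extension of quasi-plurisubharmonic functions and weak solutions to the complex Monge-Amp\`ere equation on Hermitian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every $\omega$-plurisubharmonic function on an analytic subset of a compact Hermitian space extends to the whole space. For K\"ahler metrics this solves the extension problem of Coman, Guedj and Zeriahi. We also characterize the restrictions of K\"ahler currents in big classes, and obtain continuous solutions of the complex Monge-Amp\`ere equation on locally irreducible Hermitian varieties.
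\end{abstract}

\section*{Introduction}

Consider a compact reduced complex space $X$ with a Hermitian metric $\omega$, and a closed analytic subset $V\subset X$. Every $\omega$-plurisubharmonic ($\omega$-psh) function on $X$ restricts to one on $V$. We ask whether the converse holds:
\[
	PSH(V,\omega)=PSH(X,\omega)|_V\ ?
\]
For K\"ahler manifolds this is the extension problem of Coman, Guedj and Zeriahi \cite{CGZ13, CGZ22}; see also \cite[Section 5]{DGZ}. It is the transcendental counterpart of extending sections of high powers of an ample line bundle. It also arises when one carries the theory of weak solutions of Ko\l odziej and Nguyen \cite{KN} over to singular varieties, because that theory rests on approximation by smooth $\omega$-psh functions.

We show that the answer is always positive.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a compact Hermitian space, $V\subset X$ a closed analytic subset, and $\varphi\in PSH(V,\omega)$, $\varphi\not\equiv-\infty$. For every $\varepsilon>0$ there is $\Phi\in PSH(X,\omega)$, finite and continuous on $X\setminus V$, such that
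\[
	\Phi|_V=\varphi,\qquad \sup_X\Phi\leq\sup_V\varphi+\varepsilon .
\]
If $\varphi$ is bounded, or real valued and continuous, then $\Phi$ can be chosen with the same property.
\end{theorem}

Here $X$ and $V$ may be singular, non-normal and reducible, and $\omega$ need not be closed. The proof relies on an approximation of $\varphi$ by functions which are already defined around $V$.

\begin{theorem}[approximation along a subvariety]\label{approx}
Let $\varphi\in PSH(V,\omega)$ and $h\in C(V)$ satisfy $\varphi<h$. There is a smooth strictly $\omega$-psh function $v$ on a neighbourhood of $V$ in $X$ with $\varphi<v<h$ on $V$. In particular, on any compact Hermitian space every $\omega$-psh function is a decreasing limit of smooth strictly $\omega$-psh functions.
\end{theorem}

Extension from subvarieties of Stein spaces is due to Sadullaev \cite{Sa} and Col\c toiu \cite{Co}. On compact manifolds, Theorem~\ref{main} was proved in \cite{CGZ13} for Hodge classes, and in \cite{CGZ22} for K\"ahler classes in the real N\'eron-Severi space. For general K\"ahler classes, the results known to us require $V$ to be smooth, together with a further hypothesis: that $\varphi$ is smooth and strictly $\omega$-psh \cite[Proposition 2.1]{CGZ13}, that it defines a K\"ahler current with analytic singularities \cite{CT}, or that a neighbourhood of $V$ retracts holomorphically onto $V$ \cite{NWZ}. The last assertion of Theorem~\ref{approx} is due to Demailly \cite{De92} on manifolds (see also \cite{BK}), and continuous approximation on normal K\"ahler spaces is due to Cho and Choi \cite{CC}.

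Two of our ingredients come from earlier work. Gluing a local extension to a function with poles along $V$ is classical \cite{DP, CGZ13, CT}. The new point is to glue it to \emph{the previous extension plus a very small multiple of the pole}. This makes the extensions of successive approximants decrease, and no uniform estimate is needed. The proof of Theorem~\ref{approx} works at a maximum point and uses local approximants there, an idea found in Ko\l odziej's continuity argument \cite{Ko} and in the viscosity approach \cite{EGZ}.

The method also applies to big forms, that is, to forms $\theta$ which admit a strictly $\theta$-psh function. When $\theta$ is closed, such functions are the potentials of K\"ahler currents.

\begin{theorem}\label{big}
Let $X$ be a compact connected complex manifold, $\theta$ a smooth real $(1,1)$-form, $V\subset X$ a closed analytic subset, and $\varphi\in PSH(V,\theta)$, $\varphi\not\equiv-\infty$.
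\begin{itemize}
\item[(a)] If $\varphi\leq\rho_0|_V$ for some strictly $\theta$-psh function $\rho_0$ on $X$, then $\varphi$ is the restriction of a $\theta$-psh function on $X$.
\item[(b)] The function $\varphi$ is the restriction of a strictly $\theta$-psh function on $X$ if and only if it is strictly $\theta$-psh on $V$ and satisfies the hypothesis of {\rm(a)}.
\end{itemize}
\end{theorem}

The strictness of $\rho_0$ cannot be dropped (Remark~\ref{sharp}). Finally, we obtain the main theorem of \cite{KN} on singular varieties, with a solution that extends to any ambient space.

\begin{corollary}\label{ma}
Let $V$ be a connected, locally irreducible, closed analytic subset of dimension $n\geq1$ in a compact Hermitian space $(X,\omega)$; the case $V=X$ is allowed. Let $0\leq f\in L^p(V,\omega^n)$, $p>1$, with $\int_Vf\omega^n>0$. There are $c>0$ and $u\in PSH(X,\omega)\cap C(X)$ such that
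\[
	(\omega+dd^c u|_V)^n=c\,f\,\omega^n\quad\mbox{on } V_{reg}.
\]
\end{corollary}

Bounded solutions on $V$ were constructed by Guedj and Lu \cite{GL}. Their continuity is proved in \cite{CC} for K\"ahler spaces; see \cite{Da} for continuity results in the Hermitian setting. What the corollary adds is the continuous ambient extension. Our arguments are qualitative: they give no modulus of continuity for the extensions, and they do not preserve Lelong numbers.

{\em Section~\ref{basic}} contains the definitions and two preliminary lemmas. The approximation is carried out in {\em Section~\ref{sec-approx}} and the extension in {\em Section~\ref{sec-ext}}, in a setting which covers Hermitian and big forms at once. {\em Section~\ref{sec-big}} treats big forms, and {\em Section~\ref{sec-ma}} the Monge-Amp\`ere equation.

\section{Basic properties of $\theta$-psh functions on Hermitian spaces}
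\label{basic}

All complex spaces are reduced. A \emph{chart} is a closed embedding of an open subset of $X$ into a ball of $\mathbb C^N$. Smooth functions and forms are those which are locally restrictions of smooth ones in a chart, and two forms are identified if they agree on $X_{reg}$. The pull-back of a smooth form by a holomorphic map is well defined, even if the image lies in the singular locus \cite[Lemme 1.3]{De85}. A \emph{Hermitian metric} is a $(1,1)$-form which is locally the restriction of a positive definite one. We put $dd^c=\frac i\pi\partial\bar\partial$.

For smooth real $(1,1)$-forms we write $\theta\leq\theta'$ if this holds after pull-back to every holomorphic disc. If $(X,\omega)$ is compact, every such form lies between $-C\omega$ and $C\omega$ for some $C$.

\begin{definition}
An upper semi-continuous function $u:X\to[-\infty,+\infty)$ is \emph{$\theta$-psh} if, for every holomorphic map $\gamma:\Delta\to X$ from a disc and every smooth $q$ on $\Delta$ with $dd^cq=\gamma^*\theta$, the function $u\circ\gamma+q$ is subharmonic or identically $-\infty$. It is \emph{strictly $\theta$-psh} if it is $(\theta-\epsilon\omega)$-psh for some $\epsilon>0$.
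\end{definition}

We denote the set of $\theta$-psh functions by $PSH(X,\theta)$, and we allow them to be identically $-\infty$ on some components. The following facts reduce at once to the case of a disc. Being $\theta$-psh is a local property, preserved by pull-backs, finite maxima and decreasing limits. If $\theta\leq\theta'$, then $PSH(X,\theta)\subset PSH(X,\theta')$. If $u$ is $\theta$-psh, $u'$ is $\theta'$-psh and $s,s'>0$, then $su+s'u'$ is $(s\theta+s'\theta')$-psh.

We shall use the theorem of Forn\ae ss and Narasimhan \cite[Theorem 5.3.1]{FN}: \emph{in any chart, a $0$-psh function is locally the restriction of a plurisubharmonic function on an open subset of $\mathbb C^N$.} In particular, when $\theta$ has local potentials, our definition agrees with the one used in \cite{CGZ13}.

From now on $(X,\omega)$ is compact and $V\subset X$ is a non-empty closed analytic subset.

\begin{lemma}\label{local}
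Let $\varphi\in PSH(V,\theta)$ be bounded near $x\in V$, and let $\epsilon>0$. In a chart $z$ centred at $x$ there are an arbitrarily small ball $B=\{|z|<r\}$, a number $\delta>0$, and smooth functions $\varphi_j$ defined near $\bar B$, such that
\begin{itemize}
\item[(i)] $\varphi_j$ decreases to $\varphi$ on $V\cap\bar B$;
\item[(ii)] $\varphi_j-\delta|z|^2$ is $(\theta+\epsilon\omega)$-psh near $X\cap\bar B$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\theta$ and $\omega$ to the ambient ball, with $\omega>0$. Let $q$ be a real quadratic polynomial such that $dd^cq=\theta+\frac\epsilon2\omega$ at the origin. For small $\delta>0$ we have, near the origin,
\[
	\theta\leq dd^cq\leq\theta+\epsilon\omega-\delta\,dd^c|z|^2 .
\]
By the first inequality, $\varphi+q$ is $0$-psh on $V$ near $x$. So it is the restriction of a plurisubharmonic function $p$ defined near the origin. On a neighbourhood of a small closed ball, the standard convolutions $p_j$ of $p$ are smooth, plurisubharmonic, and decrease to $p$. The functions $\varphi_j=p_j-q$ satisfy (i), and the second inequality gives (ii).
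\end{proof}

The next lemma is standard (compare \cite[Lemma 2.1]{DP}). We include a proof because $X$ may be singular.

\begin{lemma}\label{pole}
If $V\neq X$, there is a continuous $\omega$-psh function $\psi:X\to[-\infty,0]$ with $\{\psi=-\infty\}=V$.
\end{lemma}

\begin{proof}
Choose finite open covers $U'_\lambda\subset\subset U''_\lambda\subset\subset U_\lambda$ of $X$ such that the ideal sheaf of $V$ is generated on $U_\lambda$ by finitely many functions $f_{\lambda k}$. Put $\psi_\lambda=\log\sum_k|f_{\lambda k}|^2$. Any two systems of generators are locally combinations of each other. Hence there is $A>0$ with $\psi_\lambda\leq\psi_\mu+A$ on $U''_\lambda\cap U''_\mu$ for all $\lambda,\mu$. Take smooth functions $0\leq\chi_\lambda\leq1$, compactly supported in $U''_\lambda$ and equal to $1$ on $U'_\lambda$, and set
\[
	\psi_0(y)=\max\{\psi_\lambda(y)+A\chi_\lambda(y):\ y\in U''_\lambda\}.
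\]
Let $x\in U'_\mu$. If $x\notin\operatorname{supp}\chi_\lambda$, then near $x$ the term with index $\lambda$, where it occurs, does not exceed the term with index $\mu$. So near $x$ the function $\psi_0$ is the maximum of the terms with $x\in\operatorname{supp}\chi_\lambda$, and all of these are defined near $x$. Thus $\psi_0$ is continuous and $C\omega$-psh for some $C>0$. Take $\psi=(\psi_0-\max_X\psi_0)/C$.
\end{proof}

\section{Approximation along a subvariety}
\label{sec-approx}

In this section and the next we fix the following data:
\begin{itemize}
\item a smooth real $(1,1)$-form $\theta$ on $X$;
\item a continuous $(\theta-\omega)$-psh function $\rho:X\to[-\infty,0]$, with polar set $Z=\{\rho=-\infty\}$;
\item an upper semi-continuous function $g:V\to[-\infty,+\infty)$ such that
\begin{equation}\label{data}
	\rho+g\in PSH(V,\theta),\qquad g=-\infty\ \mbox{ on } V\cap Z .
\end{equation}
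\end{itemize}
For Theorems~\ref{main} and \ref{approx} one takes $\theta=\omega$, $\rho=0$, $Z=\emptyset$ and $g=\varphi$.

\begin{definition}
A real valued continuous function $v$ on an open subset of $X$ is \emph{admissible} if $\rho+v$ is strictly $\theta$-psh there.
\end{definition}

Constants are admissible, and so is the maximum of two admissible functions on their common domain.

\begin{prop}\label{germ}
Let $h\in C(V)$ satisfy $g<h$. There is an admissible function $v$ on a neighbourhood of $V$ in $X$ with $g<v<h$ on $V$. If $\rho=0$, then $v$ can be chosen smooth.
\end{prop}

\begin{proof}
{\em Reduction to a bounded strictly $\theta$-psh function.}
After subtracting a constant from $g$ and $h$, we may assume that $h\leq0$. Fix $m<\min_Vh$. The function $\max\{g,m\}$ is bounded, negative, upper semi-continuous and smaller than $h$. Hence, for a small $\tau>0$, the function
\[
	g_1=(1-\tau)\max\{g,m\}
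\]
satisfies $g\leq g_1<h$, and $(1-\tau)m<\min_Vh$. Moreover
\[
	\rho+g_1=(1-\tau)\max\{\rho+g,\rho+m\}+\tau\rho\ \in\ PSH(V,\theta-\tau\omega).
\]

{\em An envelope of germs.}
Let $\mathcal F$ be the family of admissible functions $v$, each defined on its own neighbourhood of $V$ in $X$, such that $v<h$ on $V$. Put
\[
	Q(y)=\sup_{v\in\mathcal F}v(y),\qquad y\in V .
\]
Then $Q$ is lower semi-continuous and $\min_Vh\leq Q\leq h$. Since $\mathcal F$ is stable under finite maxima, a covering argument gives the following property.
\begin{itemize}
\item[$(*)$] If $\phi$ is upper semi-continuous on a compact set $K\subset V$ and $\phi<Q$ on $K$, then $\phi<v$ on $K$ for some $v\in\mathcal F$.
\end{itemize}
It is therefore enough to prove that $g_1<Q$ on $V$.

The upper semi-continuous function $g_1-Q$ attains its maximum $M$ at some point $x\in V$. Suppose that $M\geq0$. On $V\cap Z$ we have $g_1=(1-\tau)m<Q$, so $x\notin Z$.

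{\em A local competitor.}
Apply Lemma~\ref{local} at $x$ to the function $\rho+g_1$ and the form $\theta-\tau\omega$, with $\epsilon=\tau/2$. We obtain $B$, $r$, $\delta$ and $\varphi_j$, and we may assume that $\bar B$ does not meet $Z$. Choose $0<\kappa<\delta r^2$ such that $g_1+\kappa<h$ on $V$. The functions
\[
	w_j=\varphi_j-\delta|z|^2-\rho-M+\kappa
\]
are admissible near $X\cap\bar B$. On $V\cap\bar B$ they decrease to
\[
	w_\infty=g_1-\delta|z|^2-M+\kappa .
\]
Since $M\geq0$, we have $w_\infty<h$ on $V\cap\bar B$. Since $g_1-M\leq Q$ and $\kappa<\delta r^2$, we have $w_\infty<Q$ on $V\cap\partial B$. The compact sets $\{w_j\geq h\}\cap V\cap\bar B$ and $\{w_j\geq Q\}\cap V\cap\partial B$ thus decrease to the empty set. So for some $j$ the function $w=w_j$ satisfies
\begin{equation}\label{bump}
	w<h\ \mbox{ on }V\cap\bar B,\qquad w<Q\ \mbox{ on }V\cap\partial B,\qquad w(x)\geq Q(x)+\kappa .
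\end{equation}
The last inequality holds because $w(x)\geq w_\infty(x)=g_1(x)-M+\kappa$.

{\em Gluing.}
By $(*)$ there is $v\in\mathcal F$, defined on an open set $U\supset V$, with $v>w$ on $V\cap\partial B$. The set
\[
	L=(X\cap\partial B)\setminus\{y\in U\cap\partial B:\ v(y)>w(y)\}
\]
is compact and disjoint from $V$. On the neighbourhood $U\setminus L$ of $V$ define
\[
	v'=\begin{cases}\max\{v,w\}&\mbox{in }B,\\ v&\mbox{outside }B.\end{cases}
\]
Near each point of $(U\setminus L)\cap\partial B$ we have $v'=v$. Hence $v'$ is admissible, and $v'\in\mathcal F$ by \eqref{bump}. It follows that
\[
	Q(x)\geq v'(x)\geq w(x)\geq Q(x)+\kappa ,
\]
a contradiction. So $M<0$, as required.

{\em Smoothness.}
If $\rho=0$, the functions $w_j$ are smooth. We then include only smooth functions in $\mathcal F$, and use the regularized maximum $\max_\eta$ of \cite[Lemma I.5.18]{DeB}. It preserves smooth $\theta'$-psh functions for any form $\theta'$, and
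\[
	\max\leq{\max}_\eta\leq\max+\eta,\qquad {\max}_\eta\{s,t\}=\max\{s,t\}\ \mbox{ if }|s-t|\geq2\eta .
\]
All the inequalities with $h$ are strict and hold on compact sets, so they persist for small $\eta$. This gives $(*)$. In the gluing step we also take $\eta$ so small that $v>w+2\eta$ on $V\cap\partial B$, and we define $L$ by this inequality. The rest of the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
The first assertion is Proposition~\ref{germ} with $\theta=\omega$ and $\rho=0$. For the second, take $V=X$ and continuous functions $h_j>\varphi$ decreasing to $\varphi$. Then choose inductively smooth strictly $\omega$-psh functions $v_j$ with $\varphi<v_1<h_1$ and $\varphi<v_{j+1}<\min\{v_j,h_{j+1}\}$.
\end{proof}

\section{The extension theorem}
\label{sec-ext}

We keep the data of Section~\ref{sec-approx}. There is nothing to extend if $V=X$, so we assume that $V\neq X$ and fix $\psi$ as in Lemma~\ref{pole}.

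The next lemma is the key step. It says that an admissible function can be lowered on $V$ to any smaller admissible germ, without being raised anywhere and with an arbitrarily small change away from $V$.

\begin{lemma}\label{step}
Let $u$ be admissible on $X$, let $v$ be admissible near $V$, and suppose that $v<u$ on $V$. Given $\delta>0$ and $T>0$, there is an admissible function $u'$ on $X$ such that
\begin{itemize}
\item[(i)] $u'=v$ on $V$, and $u'\leq u$ on $X$;
\item[(ii)] $u'\geq u-\delta$ on $\{\psi\geq-T\}$;
\item[(iii)] $u'\geq u-\max_V(u-v)-\delta$ on $X$.
\end{itemize}
\end{lemma}

\begin{proof}
The compact sets $\{\psi\leq-t\}$ decrease to $V$ as $t\to\infty$. Fix $t>T$ so large that $K=\{\psi\leq-t\}$ lies in the domain of $v$ and
\begin{equation}\label{onK}
	0<u-v<\max_V(u-v)+\delta\quad\mbox{on }K .
\end{equation}
Let $\epsilon>0$ be such that $\rho+u$ is $(\theta-\epsilon\omega)$-psh. Having fixed $K$, choose $\eta$ with
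\begin{equation}\label{eta}
	0<\eta<\epsilon,\qquad \eta\,t<\min\{\delta,\ \min_K(u-v)\},
\end{equation}
and define
\[
	u'=\begin{cases}\max\{u+\eta\psi,\ v\}&\mbox{on }K,\\ u+\eta\psi&\mbox{on }X\setminus K.\end{cases}
\]
On $\{\psi=-t\}$ we have $u+\eta\psi=u-\eta t>v$ by \eqref{eta}. Hence $u'=u+\eta\psi$ on a neighbourhood of $\{\psi\geq-t\}$. Near $V$ we have $u'=v$, since $\psi$ tends to $-\infty$ there. So $u'$ is real valued and continuous. The function $\rho+u+\eta\psi$ is $(\theta-(\epsilon-\eta)\omega)$-psh, and therefore $u'$ is admissible.

Property (i) follows from $\psi\leq0$ and \eqref{onK}. Outside $K$ we have $u'\geq u-\eta t>u-\delta$. This gives (ii), and also (iii) outside $K$. On $K$, property (iii) follows from $u'\geq v$ and \eqref{onK}.
\end{proof}

\begin{theorem}\label{general}
Let $g$ satisfy \eqref{data}, and let $u_0$ be an admissible function on $X$ with $g<u_0$ on $V$. There is a function $G\leq u_0$ on $X$, finite and continuous on $X\setminus V$, such that
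\[
	G|_V=g,\qquad \rho+G\in PSH(X,\theta).
\]
If $g$ is real valued and continuous, then $G$ can be chosen real valued and continuous on $X$.
\end{theorem}

\begin{proof}
Choose continuous functions $h_j>g$ on $V$, $j\geq1$, decreasing to $g$. If $g$ is real valued and continuous, take $h_j=g+2^{-j}$.

Suppose that $u_j$ is admissible on $X$ and $g<u_j$ on $V$. Proposition~\ref{germ} gives an admissible function $v$ near $V$ with
\[
	g<v<\min\{u_j,h_{j+1}\}\quad\mbox{on }V .
\]
Let $u_{j+1}$ be given by Lemma~\ref{step} applied to $u_j$ and $v$, with $\delta=2^{-j}$ and $T=j+1$. By induction we obtain a decreasing sequence of admissible functions on $X$ such that
\begin{equation}\label{seq}
	g<u_{j+1}<h_{j+1}\ \mbox{ on }V,\qquad 0\leq u_j-u_{j+1}\leq2^{-j}\ \mbox{ on }\{\psi\geq-j-1\}.
\end{equation}

Put $G=\lim u_j$. Then $\rho+G$ is a decreasing limit of $\theta$-psh functions, so it is $\theta$-psh. The first part of \eqref{seq} gives $G|_V=g$. By the second part the convergence is uniform on compact subsets of $X\setminus V$, so $G$ is finite and continuous there.

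If $h_j=g+2^{-j}$, then $\max_V(u_j-u_{j+1})\leq2^{-j}$ for $j\geq1$. By Lemma~\ref{step}(iii) we get $0\leq u_j-u_{j+1}\leq2^{-j+1}$ on $X$, and the convergence is uniform on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{general} with $\theta=\omega$, $\rho=0$, $g=\varphi$ and the constant $u_0=\sup_V\varphi+\varepsilon$, and put $\Phi=G$. If $\varphi$ is bounded, replace $\Phi$ by $\max\{\Phi,\inf_V\varphi\}$.
\end{proof}

\section{Extension for big forms}
\label{sec-big}

In this section $X$ is a compact connected complex manifold. We use Demailly's regularization theorem \cite[Proposition 3.7]{De92}, \cite[Theorem 3.2]{DP} in the following form. \emph{Let $\theta'$ be a smooth real $(1,1)$-form, $\rho_0\in PSH(X,\theta')$, $\rho_0\not\equiv-\infty$, and $\epsilon>0$. There is a function $\rho_1\geq\rho_0$ in $PSH(X,\theta'+\epsilon\omega)$ which has logarithmic poles along a proper analytic subset, possibly empty, and is smooth outside it.} In particular, $\rho_1:X\to[-\infty,+\infty)$ is continuous.

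\begin{proof}[Proof of Theorem~\ref{big}]
We may assume that $V\neq X$.

(a) After multiplying $\omega$ by a small constant, we may assume that $\rho_0$ is $(\theta-4\omega)$-psh. Regularizing and subtracting a constant, we find a continuous $(\theta-3\omega)$-psh function $\rho_1:X\to[-\infty,0]$ such that $\varphi\leq\rho_1+C$ on $V$. Choose $0<\tau<1$ so small that $3(1-\tau)\omega+\tau\theta\geq\omega$. Then $\rho=(1-\tau)\rho_1$ is $(\theta-\omega)$-psh.

With $Z=\{\rho=-\infty\}$, put $g=\varphi-\rho$ on $V\setminus Z$ and $g=-\infty$ on $V\cap Z$. Since
\[
	g\leq\tau\rho_1+C ,
\]
the function $g$ is upper semi-continuous on $V$. Also $\rho+g=\varphi$ on $V$, because both sides equal $-\infty$ on $V\cap Z$. Thus \eqref{data} holds. Theorem~\ref{general} with $u_0=C+1$ gives the extension $\Phi=\rho+G$.

(b) The conditions are clearly necessary. If they hold, choose $\epsilon>0$ so small that $\varphi$ is $(\theta-\epsilon\omega)$-psh on $V$ and $\rho_0$ is strictly $(\theta-\epsilon\omega)$-psh on $X$. Then apply (a) to the form $\theta-\epsilon\omega$.
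\end{proof}

\begin{remark}\label{sharp}
In (a) one cannot replace $\rho_0$ by an arbitrary $\theta$-psh function, even if $\theta$ is closed, semipositive and big and $\theta|_V$ is K\"ahler. The following example is of the type considered by Matsumura \cite{Ma}.

Let $\pi:X\to\mathbb P^2$ be the blow-up of the node of a nodal cubic, with exceptional curve $E$. Let $\theta=\pi^*\omega_{FS}$, and let $V$ be the strict transform of the cubic. Then $\theta|_V>0$, and $V\cap E$ consists of two points $a,b$. Take a $C^2$-small smooth function $\varphi\leq0$ on $V$ with $\varphi(a)\neq\varphi(b)$. It is strictly $\theta$-psh on $V$ and lies below the $\theta$-psh function $0$. It has no extension, because $\theta|_E=0$ forces every $\theta$-psh function on $X$ to be constant on $E$.
\end{remark}

\section{Existence of continuous solutions on a compact Hermitian variety}
\label{sec-ma}

Let $V$ be as in Corollary~\ref{ma}. Take a resolution of singularities $\pi:Y\to V$ which is a composition of blow-ups and an isomorphism over $V_{reg}$. Then $Y$ is a compact connected manifold, and $\beta=\pi^*\omega$ is semipositive and big. Fix a smooth volume form $d\mu$ on $Y$, and write $\beta_w=\beta+dd^cw$. We use three results of Guedj and Lu \cite[Sections 1 and 3]{GL}, valid for such forms and for $p>1$.
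\begin{itemize}
\item[(A)] If $0\leq F\in L^p(d\mu)$ and $\int_YF\,d\mu>0$, there are $c>0$ and a bounded $\beta$-psh function $w$ with $\beta_w^n=cF\,d\mu$.
\item[(B)] There is $\kappa>0$ such that, for every $0\leq F\in L^p(d\mu)$ with $\|F\|_p\leq\kappa$, some $\beta$-psh function $v$ satisfies $-1\leq v\leq0$ and $\beta_v^n\geq F\,d\mu$.
\item[(C)] If $w,w'$ are bounded $\beta$-psh functions and $\beta_w^n\leq\frac12\beta_{w'}^n$ on $\{w<w'\}$, then $w\geq w'$.
\end{itemize}

\begin{lemma}\label{descent}
Every bounded $\beta$-psh function $w$ on $Y$ has the form $\varphi\circ\pi$ with $\varphi\in PSH(V,\omega)$.
\end{lemma}

\begin{proof}
Since $V$ is locally irreducible, the fibres of $\pi$ are connected. The form $\beta$ vanishes on them, so $w$ is constant on each fibre by the maximum principle. Thus $w=\varphi\circ\pi$. The sets $\{\varphi\geq t\}=\pi(\{w\geq t\})$ are closed, so $\varphi$ is upper semi-continuous.

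Let $\gamma:\Delta\to V$ be holomorphic, let $dd^cq=\gamma^*\omega$, and fix $\zeta_0\in\Delta$. The map $\Delta\times_VY\to\Delta$ is proper and surjective, so some irreducible component maps onto $\Delta$. Choose a germ of curve in this component which meets the fibre over $\zeta_0$ without lying in it. It gives an integer $k\geq1$ and a holomorphic germ $\tilde\gamma$ with $\pi(\tilde\gamma(t))=\gamma(\zeta_0+t^k)$. Hence
\[
	t\mapsto(\varphi\circ\gamma+q)(\zeta_0+t^k)=w(\tilde\gamma(t))+q(\zeta_0+t^k)
\]
is subharmonic near $0$. So $\varphi\circ\gamma+q$ satisfies the sub-mean value inequality on small circles about $\zeta_0$. As $\zeta_0$ is arbitrary, it is subharmonic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ma}]
Write $\beta^n=J\,d\mu$, where $J\geq0$ is bounded. Then $(f\circ\pi)J\in L^p(d\mu)$. By (A) and Lemma~\ref{descent} there are $c>0$ and a bounded $\varphi\in PSH(V,\omega)$ such that $w=\varphi\circ\pi$ solves
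\[
	\beta_w^n=F\,d\mu,\qquad F=c\,(f\circ\pi)\,J .
\]
We may assume that $\varphi\geq0$. By Theorem~\ref{approx} there are continuous $\omega$-psh functions $\varphi_j$ on $V$ decreasing to $\varphi$. Put $w_j=\varphi_j\circ\pi$ and $A=\max_V\varphi_1$. We show that the convergence is uniform.

Fix $0<s<1$. The sets $E_j=\{w_j>w+s\}$ decrease to the empty set. By dominated convergence, $\|2s^{-n}\mathbf 1_{E_j}F\|_p\leq\kappa$ for large $j$. For such $j$, (B) gives a $\beta$-psh function $-1\leq v\leq0$ with
\[
	s^n\beta_v^n\geq2\cdot\mathbf 1_{E_j}F\,d\mu .
\]
Set $w'=(1-s)w_j+sv-s$. Since $w_j\geq0$ and $v\leq0$, we have $w'\leq w_j-s$, and so $\{w<w'\}\subset E_j$. On this set
\[
	\beta_{w'}^n\geq s^n\beta_v^n\geq2\beta_w^n .
\]
By (C) we obtain $w\geq w'\geq w_j-(A+2)s$. Hence $\varphi_j\to\varphi$ uniformly, and $\varphi$ is continuous.

Theorem~\ref{main} now extends $\varphi$ to a function $u\in PSH(X,\omega)\cap C(X)$. Since $\pi$ is an isomorphism over $V_{reg}$, the equation holds there.
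\end{proof}

\begin{remark}
Local irreducibility is needed in Corollary~\ref{ma}, although not in Theorems~\ref{main} and \ref{approx}. Take the nodal cubic and the function $\varphi$ of Remark~\ref{sharp}, and let $f$ be the density of $\theta+dd^c\varphi$ with respect to $\theta$ on the regular part of the cubic. A bounded solution lifts to the normalization. Integration gives $c=1$, so the lift equals $\varphi$ up to a constant. It therefore has two different limits at the node.
\end{remark}

\begin{thebibliography}{CGZ22}

\bibitem[BK]{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[CC]{CC} Y.-W. L. Cho and Y.-J. Choi, \emph{Continuity of solutions to complex Monge-Amp\`ere equations on compact K\"ahler spaces}, preprint.

\bibitem[CT]{CT} T. Collins and V. Tosatti, \emph{An extension theorem for K\"ahler currents with analytic singularities}, Ann. Fac. Sci. Toulouse Math. 23 (2014).

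\bibitem[Co]{Co} M. Col\c toiu, \emph{Traces of Runge domains on analytic subsets}, Math. Ann. 290 (1991).

\bibitem[CGZ13]{CGZ13} D. Coman, V. Guedj and A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).

\bibitem[CGZ22]{CGZ22} D. Coman, V. Guedj and A. Zeriahi, \emph{On the extension of quasiplurisubharmonic functions}, Anal. Math. 48 (2022).

\bibitem[Da]{Da} Q.-T. Dang, \emph{Regularity of solutions to Monge-Amp\`ere equations on compact Hermitian manifolds}, arXiv:2603.25520.

\bibitem[De85]{De85} J.-P. Demailly, \emph{Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France 19 (1985).

\bibitem[De92]{De92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[De12]{DeB} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

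\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[DGZ]{DGZ} S. Dinew, V. Guedj and A. Zeriahi, \emph{Open problems in pluripotential theory}, Complex Var. Elliptic Equ. 61 (2016), arXiv:1511.00705.

\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Viscosity solutions to degenerate complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011).

\bibitem[FN]{FN} J. E. Forn\ae ss and R. Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. 248 (1980).

\bibitem[GL]{GL} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 3: solving Monge-Amp\`ere equations on hermitian manifolds}, J. Reine Angew. Math. 800 (2023).

\bibitem[Ko]{Ko} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).

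\bibitem[KN]{KN} S. Ko\l odziej and N. C. Nguyen, \emph{Weak solutions to the complex Monge-Amp\`ere equation on Hermitian manifolds}, Contemp. Math. 644 (2015).

\bibitem[Ma]{Ma} S. Matsumura, \emph{An ampleness criterion with the extendability of singular positive metrics}, Math. Z. 273 (2013).

\bibitem[NWZ]{NWZ} J. Ning, Z. Wang and X. Zhou, \emph{On the extension of K\"ahler currents on compact K\"ahler manifolds: holomorphic retraction case}, Ann. Fac. Sci. Toulouse Math. 33 (2024).

\bibitem[Sa]{Sa} A. Sadullaev, \emph{Extension of plurisubharmonic functions from a submanifold}, Dokl. Akad. Nauk UzSSR 5 (1982).

\end{thebibliography}

\end{document}
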